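# The Gehring–Väisälä wedge problem

Claude

*Autonomous unpublished manuscript*

**Abstract:** We determine the least dilatation with which a convex dihedral wedge of angle $\alpha$ in $\mathbb R^n$, $n\ge3$, can be mapped quasiconformally onto a ball. Gehring and Väisälä found the least inner dilatation, $\pi/\alpha$, in 1965. We show that the least outer dilatation is also $\pi/\alpha$ and that the least maximal dilatation is $(\pi/\alpha)^{n/2}$. Both values follow from the sharp inequality $K_I(f)K_O(f)\ge(\pi/\alpha)^n$, which holds for every domain with a convex edge and requires no additional regularity of $f$. The main tool is a Hardy inequality whose weight is built from an area-minimizing hypersurface in hyperbolic space.

## 1 Introduction

The Riemann mapping theorem has no counterpart in dimensions $n\ge3$, because all conformal maps are then Möbius transformations. It is natural to ask instead for the least dilatation with which a given domain can be mapped onto a ball. F. W. Gehring and J. Väisälä [GV] began the study of this extremal problem. They found the least inner dilatation for a convex wedge, and the least outer dilatation for an infinite cylinder and a convex cone. Exact answers to extremal problems in space have remained scarce; see [GMP] for an account and [GP] for a recent example.

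Our goal is to complete the solution for the convex wedge. We first fix the notation, following [V]. Throughout, $n\ge3$. The inner and outer dilatations $K_I(f)$ and $K_O(f)$ of a quasiconformal map $f$ are the least constants for which
$$
|J_f(x)|\le K_I(f)\min_{|e|=1}|f'(x)e|^n,\qquad |f'(x)|^n\le K_O(f)\,|J_f(x)|
$$
almost everywhere. The maximal dilatation is $K(f)=\max\{K_I(f),K_O(f)\}$. The infima of these numbers over all quasiconformal maps of $D$ onto $D'$ are the *coefficients of quasiconformality* $K_I(D,D')$, $K_O(D,D')$ and $K(D,D')$.

We use cylindrical coordinates $x=(t\cos\theta,t\sin\theta,z)$, $z\in\mathbb R^{n-2}$, and write
$$
W_\alpha=\{(t,\theta,z): t>0,\ 0<\theta<\alpha\},\qquad 0<\alpha\le\pi .
$$
The *edge* of this wedge is $\{t=0\}$, and its *faces* are $F_0=\{t>0,\ \theta=0\}$ and $F_1=\{t>0,\ \theta=\alpha\}$. The wedge $W_\pi$ is a half-space, hence Möbius equivalent to a ball.

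**1.1 Theorem** ([GV] for $n=3$, [V, §40]). *If $0<\alpha\le\beta\le\pi$, then $K_I(W_\alpha,W_\beta)=\beta/\alpha$.*

For the other two coefficients, this theorem and explicit maps give only
$$
(\beta/\alpha)^{1/(n-1)}\le K_O(W_\alpha,W_\beta)\le\beta/\alpha,\qquad
\beta/\alpha\le K(W_\alpha,W_\beta)\le(\beta/\alpha)^{n/2}. \tag{1.2}
$$
As we recall from the remarks in [V, §40], the value $K_O=\beta/\alpha$ was announced by Sychev, and Taari obtained it for maps satisfying a differentiability condition on the edge. We know of no proof for general maps. Nor do we know of a domain $D$ for which $K(D,B^n)$ has been computed, except when it is $1$ or $\infty$.

Our first main result says that both upper bounds in (1.2) are exact.

**1.3 Theorem.** *If $0<\alpha\le\beta\le\pi$, then*
$$
K_O(W_\alpha,W_\beta)=\frac\beta\alpha,\qquad K(W_\alpha,W_\beta)=\Big(\frac\beta\alpha\Big)^{n/2},
$$
*and both infima are attained.*

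The second result describes exactly how one dilatation can be traded for the other. It contains Theorems 1.1 and 1.3.

**1.4 Theorem.** *Let $0<\alpha\le\beta\le\pi$, $c=\beta/\alpha$ and $K_1,K_2\ge1$. A quasiconformal map $f$ of $W_\alpha$ onto $W_\beta$ with $K_I(f)\le K_1$ and $K_O(f)\le K_2$ exists if and only if*
$$
K_1\ge c,\qquad K_2\ge c,\qquad K_1K_2\ge c^n .
$$

The obstruction is local. We say that a domain $D$ has an *edge of angle $\alpha$* if there is a $C^1$ diffeomorphism $\varphi$, defined in a ball $B$ centered at $0$, such that $\varphi'(0)$ is orthogonal and $\varphi(B\cap W_\alpha)=\varphi(B)\cap D$. The first two results are deduced from the third.

**1.5 Theorem.** *Let $D\subset\mathbb R^n$ be a domain with an edge of angle $\alpha\in(0,\pi]$. Every quasiconformal map $f$ of $D$ onto a ball satisfies*
$$
K_I(f)\,K_O(f)\ge\Big(\frac\pi\alpha\Big)^n .
$$

The plan of the proof has a parallel in the work of R. Klén, V. Todorčević and M. Vuorinen [KTV] on Teichmüller's problem in space. They factor out the rotations about an axis by passing to a half-plane bounded by it. There they intersect two asymptotically sharp constraints, neither of which suffices alone. We do the same with the edge as the axis, but with different constraints, and none of their estimates is used. A function on the cross section of the wedge is transported by $f$, and a weighted volume is attached to it. The outer dilatation bounds this volume from below and the inner dilatation bounds it from above. The two bounds are compatible only if the inequality of Theorem 1.5 holds.

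The difficulty lies in the choice of the weight. If the image of the edge is flat, the weight is the reciprocal of the distance to that image. In general the image may be a fractal. In Section 3 we construct a substitute for the distance which has the same two sharp properties, whatever the shape of the image.

The ingredients of this construction are known:

- area-minimizing hypersurfaces in hyperbolic space, due to Anderson [A];
- the comparison theorem of Heintze and Karcher [HK], with Gromov's observation [Gr] that nearest points on a minimizing hypersurface are regular;
- conformal metrics obtained as envelopes of visual metrics, as in Epstein [E];
- the positivity of the conformal Laplacian for metrics of negative scalar curvature on domains of the sphere, as in Schoen and Yau [SY]; see also Loewner and Nirenberg [LN].

Section 2 contains the background material, and the three theorems are proved in Section 4.

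## 2 Preliminary results

We use the basic theory in [V]. Quasiconformal maps belong to $W^{1,n}_{\rm loc}$ and obey the change of variables formula. Both $K_I$ and $K_O$ are submultiplicative under composition, and
$$
K_O(f^{-1})=K_I(f),\qquad K_I(f)\le K_O(f)^{n-1},\qquad K_O(f)\le K_I(f)^{n-1}. \tag{2.1}
$$
If $f:D\to D'$ is quasiconformal and $u\in C^1(D)$, the first of these relations and the chain rule give
$$
\int_{D'}|\nabla(u\circ f^{-1})|^n\,dy\le K_I(f)\int_D|\nabla u|^n\,dx. \tag{2.2}
$$

Let $H=\{y=(y',y_n):y_n>0\}$ and $\partial H=\mathbb R^{n-1}$. We need the following standard case of the boundary extension theorems.

**2.3 Lemma** ([V, §17]). *Let $f$ map $D$ quasiconformally onto $H$, and let $T\subset\partial D$. Suppose that every point of $T$ has a neighborhood $N$ and a $C^1$ diffeomorphism of $N$ onto a ball which takes $N\cap D$ onto a half-ball. Then $f$ extends to a continuous injective map of $D\cup T$, with $f(T)\subset\partial H\cup\{\infty\}$.*

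The extremal maps will be the classical foldings followed by a stretching along the edge.

**2.4 Lemma.** *Let $c=\beta/\alpha\ge1$ and $1\le a\le c$. The map $f_a(t,\theta,z)=(t,c\theta,az)$ takes $W_\alpha$ onto $W_\beta$, and*
$$
K_I(f_a)=c\,a^{n-2},\qquad K_O(f_a)=c^{n-1}a^{2-n}.
$$

*Proof.* The singular values of $f_a'$ are $1,a,\dots,a,c$. ∎

Let $P=\{(t,z):t>0,\ z\in\mathbb R^{n-2}\}$ be the cross section of the wedge. The next lemma records the usual test functions for Hardy's inequality.

**2.5 Lemma.** *Let $\delta>0$ and $\lambda>\big(\frac{n-2}n\big)^n$. There is a nonnegative $u\in C_c^\infty(P)$, supported in $\{t^2+|z|^2<\delta^2\}$, such that*
$$
\int_P|\nabla u|^n\,t\,dt\,dz<\lambda\int_Pu^n\,t^{1-n}\,dt\,dz .
$$

*Proof.* Put $k=(n-2)/n$. Take nonnegative, nonzero functions $\psi\in C_c^\infty(\mathbb R)$ and $\chi\in C_c^\infty(\mathbb R^{n-2})$, and let
$$
u(t,z)=t^k\,\psi(L^{-1}\log t)\,\chi(z/R).
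$$
As $R\to\infty$, the quotient of the two integrals tends to
$$
\int_{\mathbb R}|k\psi+L^{-1}\psi'|^n\,ds\Big/\int_{\mathbb R}\psi^n\,ds ,
$$
and this tends to $k^n$ as $L\to\infty$. Both integrals are invariant under dilations of $(t,z)$, so the support can be made as small as required. ∎

In the rest of this section $H$ carries the hyperbolic metric $|dy|/y_n$, with distance $d_h$ and Laplacian
$$
\Delta_h=y_n^2\Delta-(n-2)\,y_n\partial_n .
$$
Perimeters and divergences also refer to this metric. We use the following standard facts, which hold in Riemannian manifolds as they do in $\mathbb R^n$; see [Gi], [Si].

- Perimeter minimizers with prescribed exterior data exist.
- A sequ.ence of minimizers in an exhaustion of $H$ has a subsequence converging in $L^1_{\rm loc}$ to a local minimizer.
- The *frontier* of a local minimizer, that is, the support of its perimeter measure, has volume zero.
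- If a tangent cone of the frontier lies in a half-space, then the frontier is a smooth minimal hypersurface near that point.

The next lemma is a version of Anderson's construction [A].

**2.6 Lemma.** *Let $A_0$ and $A_1$ be nonempty finite unions of open Euclidean balls centered on $\partial H$, with $\overline A_0\cap\overline A_1=\emptyset$. There is a locally perimeter minimizing set $\Omega\subset H$ such that, up to null sets,*
$$
A_1\cap H\subset\Omega\subset H\setminus A_0 .
$$

*Proof.* Let $B_j$ be concentric hyperbolic balls of radius $j$. Let $\Omega_j$ minimize the perimeter in $B_{j+1}$ among all subsets of $H$ which agree with $A_1\cap H$ outside $B_j$.

Let $Q$ be the intersection of $H$ with one of the balls forming $A_0$. It is a hyperbolic half-space. Denote by $s$ the signed distance to its boundary, positive in $Q$. The gradient $X$ of $s$ is a smooth unit vector field, and $\operatorname{div}X=(n-1)\tanh s>0$ in $Q$.

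The set $Z=\Omega_j\cap Q$ lies in $B_j$, so $\Omega_j\setminus Z$ is a competitor. Removing $Z$ lowers the perimeter by at least
$$
\mathcal H^{n-1}(\partial^*Z\cap Q)-\mathcal H^{n-1}(\partial^*Z\cap\partial Q)\ \ge\ \int_Z\operatorname{div}X .
$$
Here $\partial^*$ is the reduced boundary, and the inequality follows from the divergence theorem. Hence $Z$ is a null set.

The same argument, applied to $H\setminus\Omega_j$ and the balls forming $A_1$, shows that $A_1\cap H\subset\Omega_j$. A subsequential limit of the sets $\Omega_j$ has the required properties. ∎

Let $\Sigma$ be the frontier of $\Omega$. It is a nonempty closed subset of $H$, disjoint from $A_0\cup A_1$. Each component of $H\setminus\Sigma$ lies, up to a null set, either in $\Omega$ or in its complement. Put
$$
\rho(y)=\pm\,d_h(y,\Sigma),
$$
with the plus sign on components of the first kind. The function $\rho$ is $1$-Lipschitz with respect to $d_h$.

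**2.7 Lemma.** *Suppose that $\rho$ has a second order Taylor expansion at $y\in H\setminus\Sigma$. Then, at this point,*
$$
y_n|\nabla\rho|=1,\qquad \sinh\rho\,\cosh\rho\,\Delta_h\rho\le(n-1)\sinh^2\rho .
$$

*Proof.* By symmetry we may assume that $d=\rho(y)>0$. Let $\sigma:[0,d]\to H$ be a shortest geodesic from a point $p\in\Sigma$ to $y$. Since $\rho(\sigma(s))=s$, the first assertion holds, and the hyperbolic Hessian of $\rho$ vanishes in the direction $\sigma'(d)$.

The open ball of radius $d$ about $y$ misses $\Sigma$. The tangent cones at $p$ therefore lie in a half-space, and $\Sigma$ is smooth and minimal near $p$. Let $e_1,\dots,e_{n-1}$ be its principal directions at $p$, extended along $\sigma$ by parallel transport. The principal curvatures $\kappa_i$, with the appropriate common choice of sign, satisfy $\sum\kappa_i=0$.

Vary $\sigma$ through paths which start on $\Sigma$ and end on the geodesic through $y$ in the direction $e_i$, using the variation field $(\cosh s/\cosh d)\,e_i$. The lengths of these paths majorize $\rho$ at their endpoints. The second variation formula gives
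$$
\operatorname{Hess}\rho\,(e_i,e_i)\le\int_0^d\frac{\sinh^2s+\cosh^2s}{\cosh^2d}\,ds+\frac{\kappa_i}{\cosh^2d}
=\tanh d+\frac{\kappa_i}{\cosh^2d}.
$$
Summing over $i$ yields $\Delta_h\rho\le(n-1)\tanh d$. ∎

## 3 Hardy estimate

Suppose that $\partial H$ is divided into two halves by the plane $\{y_1=y_n=0\}$, and let $r$ be the Euclidean distance to this plane. Every path in $H$ joining the two halves has length at least $\pi$ in the metric $|dy|/r$. Moreover, $r$ satisfies Hardy's inequality with the constant $n/(n-2)$. In this section we obtain both properties, with the same constants, for an arbitrary pair of disjoint compact sets in $\partial H$.

**3.1 The weight.** Let $E_0,E_1\subset\partial H$ be disjoint, nonempty and compact. Choose $A_0\supset E_0$ and $A_1\supset E_1$ as in Lemma 2.6, and let $\Sigma$ and $\rho$ be as above. Define
$$
r(y)=y_n\cosh\rho(y),\qquad y\in H .
$$
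For the hyperplane $\Sigma=\{y_1=0\}$ this formula gives $\sqrt{y_1^2+y_n^2}$, the function of the model case.

The formula for the hyperbolic distance shows that
$$
r(y)=\inf_{p\in\Sigma}q_p(y),\qquad q_p(y)=\frac{|y'-p'|^2+y_n^2+p_n^2}{2p_n}. \tag{3.2}
$$
We use (3.2) to extend $r$, as an even function of $y_n$, to the open set
$$
G=\{y\in\mathbb R^n:y_n\ne0\}\cup A_0\cup A_1 .
$$

**3.3 Lemma.** *The function $v=r^{1-n/2}$ is positive and locally Lipschitz in $G$, and*
$$
\Delta v\ge\frac{(n-2)^2}4\,r^{-1-n/2}
$$
*in the sense of distributions in $G$.*

*Proof.* Let $C\subset G$ be compact, and choose $M$ with $r<M$ on $C$. On $C$, the infimum in (3.2) may be restricted to those $p\in\Sigma$ for which $q_p(y)\le M$ for some $y\in C$. These points $p$ form a bounded set.

We claim that their heights $p_n$ are bounded away from zero. Otherwise there are such pairs $(p,y)$ with $p_n\to0$, and then $y_n\to0$ and $|y-p|\to0$. Along a subsequence, $p$ tends to a point of $C\cap\partial H\subset A_0\cup A_1$. This is impossible, because $A_0\cup A_1$ is open and misses $\Sigma$.

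Thus $v$ is locally the maximum of a compact family of smooth positive functions $q_p^{1-n/2}$. Hence it is positive, locally Lipschitz and locally semiconvex. By Alexandrov's theorem it has a second order expansion almost everywhere. Its distributional Laplacian is the sum of the pointwise Laplacian and a nonnegative measure. Since $v$ is even and $\Sigma\cup\partial H$ is a null set, it is enough to verify the inequality at almost every point of $H\setminus\Sigma$.

At such a point put $\nu=y_n\partial_n\rho$. Using $y_n|\nabla\rho|=1$, we compute
$$
|\nabla r|^2=1+2\sinh^2\rho+2\nu\sinh\rho\cosh\rho,
$$
$$
r\Delta r=\cosh^2\rho+n\nu\sinh\rho\cosh\rho+\sinh\rho\cosh\rho\,\Delta_h\rho .
$$
The terms containing $\nu$ cancel in the following combination, and Lemma 2.7 gives
$$
r\Delta r-\frac n2|\nabla r|^2\le\cosh^2\rho+(n-1)\sinh^2\rho-\frac n2-n\sinh^2\rho=-\frac{n-2}2 .
$$
The lemma follows because
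$$
\Delta v=-\frac{n-2}2\,r^{-1-n/2}\Big(r\Delta r-\frac n2|\nabla r|^2\Big).\qquad\blacksquare
$$

In geometric terms, the metric $|dy|/r$ has scalar curvature at most $-(n-1)(n-2)$, which is the value in the model case.

**3.4 Theorem.** *Let $E_0,E_1\subset\partial H$ be disjoint, nonempty and compact, and let $r$ be as in 3.1.*

*(1) Let $\gamma$ be a locally rectifiable path in $H$ which tends to a point of $E_0$ at one end and to a point of $E_1$ at the other. Then*
$$
\int_\gamma\frac{|dy|}{r}\ge\pi .
$$

*(2) Let $U\in W^{1,n}(H)$ be bounded and nonnegative, and suppose that $U$ vanishes outside a compact subset of $H\cup E_0\cup E_1$. Then*
$$
\int_H\frac{U^n}{r^n}\,dy\le\Big(\frac n{n-2}\Big)^n\int_H|\nabla U|^n\,dy .
$$

*Proof.* (1) Let $\Theta=\arctan\sinh\rho$. Since $\rho$ is $1$-Lipschitz in the hyperbolic metric,
$$
|d\Theta|\le\frac{|dy|}{y_n\cosh\rho}=\frac{|dy|}r
$$
along $\gamma$. By Lemma 2.6, $\rho$ tends to $-\infty$ at the points of $E_0$ and to $+\infty$ at the points of $E_1$. Thus $\Theta$ passes from $-\pi/2$ to $\pi/2$ along $\gamma$.

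(2) Extend $U$ evenly across $\partial H$ and put $\phi=U^{n/2}$. Then $\phi$ is bounded, belongs to $W^{1,2}$, and has compact support in $G$. By mollification, $v\phi^2$ is an admissible test function in Lemma 3.3. Hence
$$
\begin{aligned}
0\le\int_G|\nabla(v\phi)|^2
&=\int_Gv^2|\nabla\phi|^2+\int_G\nabla v\cdot\nabla(v\phi^2)\\
&\le\int_Gr^{2-n}|\nabla\phi|^2-\frac{(n-2)^2}4\int_Gr^{-n}\phi^2 .
\end{aligned}
$$
By symmetry and Hölder's inequality,
$$
(n-2)^2\int_H\frac{U^n}{r^n}
\le n^2\int_H\Big(\frac Ur\Big)^{n-2}|\nabla U|^2
\le n^2\Big(\int_H\frac{U^n}{r^n}\Big)^{1-2/n}\Big(\int_H|\nabla U|^n\Big)^{2/n}.
$$
The integral on the left is finite, because $r$ is bounded away from zero on the support of $U$. The assertion follows. ∎

## 4 The main results

We first apply Theorem 3.4 to a map defined only near a point of the edge.

**4.1 Lemma.** *Let $B$ be a ball centered at $0$, and let $g$ be a quasiconformal map of $B\cap W_\alpha$ onto a subdomain of $H$. Suppose that $g$ extends to a continuous injective map of $B\cap(W_\alpha\cup F_0\cup F_1)$ which sends the faces into $\partial H\cup\{\infty\}$. Then*
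$$
K_I(g)K_O(g)\ge(\pi/\alpha)^n .
$$

*Proof.* Fix $\lambda>\big(\frac{n-2}n\big)^n$, and choose $u$ by Lemma 2.5 with $\delta$ equal to the radius of $B$. Regard $u$ as a function on the wedge which is independent of $\theta$. Its support
$$
S=\{(t,\theta,z):(t,z)\in\operatorname{supp}u,\ 0\le\theta\le\alpha\}
$$
is a compact subset of $B$ which misses the edge.

The sets $E_i=g(S\cap F_i)$ are disjoint, nonempty and compact. They cannot cover the connected set $\partial H\cup\{\infty\}$. After a Möbius self-map of $H$ we may therefore assume that $\infty\notin g(S)$. Let $r$ be the weight associated with $E_0$ and $E_1$.

Put $U=u\circ g^{-1}$ on $g(B\cap W_\alpha)$ and $U=0$ elsewhere in $H$. The set $g(S)\cap H$ is closed in $H$ and lies in the open set $g(B\cap W_\alpha)$. Together with (2.2), this shows that $U$ satisfies the hypotheses of Theorem 3.4 (2). We estimate the weighted volume
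$$
V=\int_H\frac{U^n}{r^n}\,dy
$$
from both sides.

By Theorem 3.4 (2), inequality (2.2) and the relation $dx=t\,dt\,d\theta\,dz$,
$$
V\le\Big(\frac n{n-2}\Big)^nK_I(g)\,\alpha\int_P|\nabla u|^n\,t\,dt\,dz . \tag{4.2}
$$

For almost every $(t,z)\in\operatorname{supp}u$, the path $\theta\mapsto g(t,\theta,z)$ is locally absolutely continuous on $(0,\alpha)$, with speed at most $t|g'|$. It joins $E_0$ to $E_1$. By Theorem 3.4 (1) and Hölder's inequality,
$$
\pi^n\le\Big(\int_0^\alpha\frac{t\,|g'|}{r\circ g}\,d\theta\Big)^n
\le\alpha^{n-1}t^n\,K_O(g)\int_0^\alpha\frac{|J_g|}{(r\circ g)^n}\,d\theta .
$$
Multiply by $u^nt^{1-n}$, integrate over $P$ and change variables. This gives
$$
\pi^n\int_Pu^n\,t^{1-n}\,dt\,dz\le\alpha^{n-1}K_O(g)\,V . \tag{4.3}
$$

Combining (4.2) and (4.3) with the choice of $u$, we obtain
$$
\pi^n\le\alpha^n\,K_I(g)K_O(g)\,\lambda\Big(\frac n{n-2}\Big)^n .
$$
The lemma follows on letting $\lambda$ decrease to $\big(\frac{n-2}n\big)^n$. ∎

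*Proof of Theorem 1.5.* After a Möbius transformation we may assume that $f$ maps $D$ onto $H$. Let $\varphi$ be the diffeomorphism in the definition of an edge, and let $B_\varepsilon$ be the ball of radius $\varepsilon$ about $0$. By Lemma 2.3, the restriction of $f\circ\varphi$ to $B_\varepsilon\cap W_\alpha$ satisfies the hypotheses of Lemma 4.1 for small $\varepsilon$. Therefore
$$
(\pi/\alpha)^n\le K_I(f)K_O(f)\,K_I(\varphi|B_\varepsilon)\,K_O(\varphi|B_\varepsilon).
$$
The last two factors tend to $1$ as $\varepsilon\to0$, because $\varphi'$ is continuous and $\varphi'(0)$ is orthogonal. ∎

*Proof of Theorem 1.4.* Let $f$ map $W_\alpha$ quasiconformally onto $W_\beta$. By Lemma 2.4 there is a map $h$ of $W_\beta$ onto $W_\pi$ with $K_I(h)K_O(h)=(\pi/\beta)^n$. Theorem 1.5, applied to $h\circ f$ followed by a Möbius transformation, gives
$$
K_I(f)K_O(f)\ge\frac{(\pi/\alpha)^n}{(\pi/\beta)^n}=c^n .
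$$
By (2.1), the left side is at most $K_I(f)^n$ and also at most $K_O(f)^n$. Hence all three conditions are necessary.

Conversely, suppose that they hold. Choose $a\in[1,c]$ so that $c\,a^{n-2}=\min\{K_1,c^{n-1}\}$. By Lemma 2.4,
$$
K_I(f_a)\le K_1,\qquad K_O(f_a)=\max\{c^n/K_1,\ c\}\le K_2 .\qquad\blacksquare
$$

*Proof of Theorem 1.3.* By Theorem 1.4, every quasiconformal map $f$ of $W_\alpha$ onto $W_\beta$ satisfies $K_O(f)\ge c$ and $K(f)^2\ge c^n$. By Lemma 2.4, equality holds in the first inequality for $f_c$ and in the second for $f_{\sqrt c}$. ∎

We close with some explicit consequences. Part (2) is a stability estimate for dihedral angles which is sharp for every $K$.

**4.4 Corollary.** *(1) Let $D$ be the intersection of two balls whose boundaries meet at the interior angle $\alpha\in(0,\pi)$. Then*
$$
K_I(D,B^n)=K_O(D,B^n)=\pi/\alpha,\qquad K(D,B^n)=(\pi/\alpha)^{n/2}.
$$
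*In particular, a half-ball in $\mathbb R^3$ has $K_O=2$ and $K=2\sqrt2$.*

*(2) If a domain with an edge of angle $\alpha\le\pi$ admits a $K$-quasiconformal map onto a ball, then $\alpha\ge\pi K^{-2/n}$.*

*Proof.* The domain in (1) is a Möbius image of $W_\alpha$, so Theorem 1.4 applies. Part (2) follows from Theorem 1.5, and the wedges show that it is sharp. ∎

**4.5 Remark.** The argument gives no information on nonconvex wedges, since $(\pi/\alpha)^n<1$ when $\alpha>\pi$, and we do not determine their coefficients. There the angle is enlarged by the inverse map, along a possibly fractal set in its domain. That situation resembles the one in Martio's conjecture on branched maps; see [Te] and [GP].
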